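\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{Im}

\title{\bf\Large Edge universality of random quantum channels}
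\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Phi$ be a quantum channel on $n\times n$ matrices with $d$ Kraus operators, built from a Haar isometry or from $d$ independent Haar unitaries, and let $N=n^2-1$. For $n^{\tau}\le d\le n^{1/\tau}$, with any fixed $\tau>0$, we prove that the eigenvalues of $\sqrt d\,\Phi$ near the unit circle have the local statistics of the real Ginibre ensemble. We also show that the second eigenvalue satisfies
\[
\sqrt d\,|\lambda_2|=1+\sqrt{\frac{\gamma_N}{4N}}+\frac{\mathcal G_N}{\sqrt{4N\gamma_N}}\,,\qquad \gamma_N=\log\frac{N}{2\pi(\log N)^2}\,,
\]
where $\mathcal G_N$ converges to a Gumbel law. The case $d=n^2$ is the uniform distribution on the set of all channels. For this case our results establish, at the spectral edge, a conjecture of Bruzda, Cappellini, Sommers and \.Zyczkowski.
\end{abstract}

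\section{Introduction}

A quantum channel is a completely positive, trace preserving linear map on $M_n=\C^{n\times n}$. We study the two standard random channels with $d$ Kraus operators,
\[
\text{(I)}\quad \Phi(x)=\Tr_{\C^d}(VxV^*)\,,\qquad\qquad \text{(II)}\quad \Phi(x)=\frac1d\sum_{s=1}^dU_sxU_s^*\,.
\]
Here $V:\C^n\to\C^n\otimes\C^d$ is a Haar distributed isometry, and $U_1,\dots,U_d$ are independent Haar unitaries. For $d=n^2$, model (I) is the normalized Lebesgue measure on the convex body of all channels \cite{KNPPZ}. Model (II) is the non-Hermitian quantum expander of Hastings \cite{Has}.

Order the eigenvalues of $\Phi$ so that $1=\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_{n^2}|$. Let $N=n^2-1$, and let $e_1,\dots,e_N$ be a Hilbert--Schmidt orthonormal basis of the traceless Hermitian matrices. Their span is invariant under $\Phi$. We define the real $N\times N$ matrix
\begin{equation}\label{X}
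X_{ab}=\tilde d^{\,1/2}\,\Tr\big(e_a\Phi(e_b)\big)\,,
\end{equation}
where $\tilde d=(n^2d^2-1)/(Nd)$ in model (I) and $\tilde d=d$ in model (II). In both cases $\tilde d=d(1+O(n^{-2}))$. The entries of $X$ are centered and uncorrelated with variance $1/N$, and its eigenvalues are $\tilde d^{\,1/2}\lambda_i$ for $i\ge2$. We write $W$ for the real Ginibre matrix, whose $N^2$ entries are independent $\mathcal N(0,1/N)$ variables.

Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ} conjectured that the spectral statistics of a rescaled uniform channel are asymptotically those of the real Ginibre ensemble. The edge of the spectrum is of particular interest, because $|\lambda_2|$ is the rate at which the iterates of $\Phi$ approach equilibrium. The works \cite{Has,Pis,GJN,LY,Tim} bound $|\lambda_2|$, or the second singular value, at the leading order $d^{-1/2}$. Global laws for singular values and for self-adjoint variants were obtained in \cite{AN,LSY}. We know of no published result on the local statistics of $X$ or on the fluctuations of $|\lambda_2|$.

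Much more is known for matrices with independent entries. Edge universality was proved in \cite{TV} under four matching moments, in \cite{CES} without moment matching, and by He \cite{He} for sparse Erd\H os--R\'enyi digraphs. The Gumbel law for the spectral radius was proved in \cite{RS} for $W$, and in \cite{CEX} for complex i.i.d.\ matrices. The entries of \eqref{X}, however, are strongly dependent: there are about $n^4$ of them, and they are functions of only $O(dn^2)$ random parameters.

For an $N\times N$ random matrix $Y$ with eigenvalues $\lambda_i^Y$, and for $\mathbf w\in\C^k$, the rescaled $k$-point correlation measure is
\[
\mathcal C^Y_{\mathbf w}(F)=\E\sum_{i_1,\dots,i_k\text{ distinct}}F\Big(\sqrt N(\lambda^Y_{i_1}-w_1),\dots,\sqrt N(\lambda^Y_{i_k}-w_k)\Big)\,.
\]
For $Y=W$ it is Pfaffian and explicitly known \cite{BS,Sin}. Our first result is the following.

\begin{theorem}\label{thm1}
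Fix $\tau\in(0,1]$ and let $n^\tau\le d\le n^{1/\tau}$. There is $c=c(\tau)>0$ such that the following holds in both models. For any fixed $k$, any $w_1,\dots,w_k$ on the unit circle and any fixed $F\in C_c^\infty(\C^k)$,
\[
\mathcal C^X_{\mathbf w}(F)=\mathcal C^W_{\mathbf w}(F)+O(n^{-c})\,.
\]
\end{theorem}

Theorem \ref{thm1} concerns finitely many microscopic windows, whereas $|\lambda_2|$ is a maximum over about $n$ of them. Our second result determines its distribution.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, the following statements hold.
\begin{enumerate}
\item[(i)] Let $\gamma_N=\log N-2\log\log N-\log2\pi$. For every $x\in\R$,
\[
\lim_{n\to\infty}\PP\bigg(\sqrt d\,|\lambda_2|\le1+\sqrt{\frac{\gamma_N}{4N}}+\frac{x}{\sqrt{4N\gamma_N}}\bigg)=\exp\Big(-\frac12\e^{-x}\Big)\,.
\]
\item[(ii)] For any fixed $\varepsilon>0$, we have $\sqrt d\,|\lambda_2|\le1+n^{-1+\varepsilon}$ with very high probability.
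\item[(iii)] Fix $C_0,\varepsilon>0$. With very high probability, every solution of $\Phi(u)=\lambda u$ with $\lambda\ne1$ and $\sqrt d\,|\lambda|\ge1-C_0/n$ satisfies $\|u\|_{\op}\le n^{-1/2+\varepsilon}\|u\|_{\mathrm{HS}}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Every matrix satisfies $\|u\|_\op\ge n^{-1/2}\|u\|_{\mathrm{HS}}$. Thus (iii) says that the slowest modes of $\Phi$, viewed as vectors in $\C^n\otimes\C^n$, are almost maximally entangled. We make no claim about the bulk of the spectrum, or about bounded $d$.
\end{remark}

\subsection{Proof outline and new ideas}

\subsubsection*{The cusp and slowly decaying cumulants}
The guiding idea is taken from \cite{He}. When $|z|\approx1$, the singular value density of $X-z$ has a cusp at zero. The diagonal blocks of the Hermitized Green function at $\ii\eta$ are therefore small, of size $\rho=\eta^{1/3}$. He observed that this smallness suppresses the higher cumulants of a sparse digraph, however small a power of $N$ the degree is. We show that a random channel is a noncommutative version of such a digraph, with $d$ in the role of the degree. Its $k$-th cumulant is $(n\sqrt d)^{2-k}$ times a bounded combination of products of normalized traces (Lemma \ref{cumulant}). We obtain this by combining the Laplacian on trace polynomials \cite{Lev} with an iteration in the spirit of \cite{NP}.

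\subsubsection*{Noncommutative power counting}
We replace entrywise bounds by bounds on partial traces of the Green function. We split the Green function dyadically according to the singular values, and use the noncommutative Khintchine inequality to write each piece as an average of product tensors. A term of order $k$ whose pieces live at singular values $s_1^3\ge\dots\ge s_k^3$ then has size at most
\begin{equation}\label{outline}
d^{1-k/2}\,\frac{s_3\cdots s_k}{s_1s_2}\,,\qquad \rho\le s_k\le\dots\le s_1\le1\,,
\end{equation}
up to a small power of $n$. This is negligible for all $k\ge4$, and it replaces the generalized Ward identity of \cite{He}. The bound holds at every $\eta$, and it applies to the partial traces themselves. Hence they can be controlled by a self-consistent comparison with $W$, as in \cite{KY}, and no self-consistent equation has to be solved. Long Gaussian interpolations at a spectral edge were used before in \cite{LS,CES}.

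\subsubsection*{The third cumulant}
For $k=3$ the bound \eqref{outline} loses a factor $1/\rho$. In \cite{He} the analogous terms are expanded again through the resolvent identity, and they reappear with a small coefficient. We use the same mechanism, but apply it to three indices at once. Every new term then either has order at least four, or is a third order term with an extra factor $d^{-1/2}$.

\subsubsection*{From log-determinants to eigenvalues}
Girko's formula normally requires a separate lower bound on the least singular value. We avoid this by using the subharmonicity of $\log|\det(X-z)|$. To treat all windows together we use a smooth maximum, as in \cite{CCK}. This reduces the Gumbel law to \cite{RS} and to a tail estimate for the least singular value of $W-z$.

\subsection*{Organization}
Section \ref{sec2} contains the cumulant expansion and the tensor norm estimates. Section \ref{sec3} proves the bounds that we need for $W$. The comparison of $X$ with $W$ is carried out in Section \ref{sec4}. In Section \ref{sec5} we deduce the two theorems.

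\subsection*{Conventions}
Throughout, $n$ is large, and constants $c,C$ may depend on all fixed parameters. An event has \emph{very high probability} if its complement has probability $O(n^{-D})$ for every fixed $D$. We write $Y\prec Y'$ if, for every fixed $\varepsilon>0$, the bound $|Y|\le n^\varepsilon Y'$ holds with very high probability. Such statements are uniform in the parameters that are not fixed. We write $\tr=n^{-1}\Tr$ on $M_n$, $|x|$ for the Euclidean norm, $\|T\|$ for the operator norm, $|T|=(T^*T)^{1/2}$, and $\rad$ for the spectral radius.

\section{Notations and preliminaries}\label{sec2}

Fix an arbitrary $\delta\in(0,\tau/1000)$, so that $d\ge n^{1000\delta}$. We set
\[
q=n\sqrt d\,,\qquad \eta_0=n^{-3/2-\delta}\,,\qquad \bD=\{z\in\C:1-n^{-1+\delta}\le|z|\le n^{1/\tau}\}\,,\qquad\kappa=|z|^2-1\,,
\]
and $\kappa_-=\max(-\kappa,0)$. Note that $\rad(X)\le\tilde d^{\,1/2}\le n^{1/\tau}$. With $W$ independent of $X$, let
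\[
X^t=\sqrt t\,X+\sqrt{1-t}\,W\,,\qquad t\in[0,1]\,.
\]

For $A=X^t-z$ and $\eta>0$, the Green function is
\[
G=\begin{pmatrix}-\ii\eta&A\\A^*&-\ii\eta\end{pmatrix}^{-1}=\begin{pmatrix}\ii P_1&R\\R^*&\ii P_2\end{pmatrix},
\]
where $P_1=\eta(AA^*+\eta^2)^{-1}$, $P_2=\eta(A^*A+\eta^2)^{-1}$ and $R=A(A^*A+\eta^2)^{-1}$. Let $\sigma_z$ be the least singular value of $A$, and put
\[
L_z(\eta)=\log\det(A^*A+\eta^2)\,,\qquad S_z(\eta)=\eta\Tr P_1=\eta\Tr P_2\,.
\]
Comparing the contributions of each singular value, we find
\begin{gather}
S_z(\eta)\le L_z(2\eta)-L_z(\eta)\le3S_z(\eta)\,,\label{SL}\\
0\le L_z(\eta)-L_z(0)\le2S_z(\eta)\quad\text{if }S_z(\eta)\le1/2\,,\label{L0}\\
S_z(\eta)\le2(\eta/\eta')^2S_z(\eta')\quad\text{if }\sigma_z\ge\eta'\,.\label{Sgap}
\end{gather}
Let $\partial_{ab}$ be the derivative in the $(a,b)$ entry of the matrix, and write $b'=b+N$. Then
\begin{equation}\label{diff}
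\partial_{ab}G_{uv}=-G_{ua}G_{b'v}-G_{ub'}G_{av}\,,\qquad\partial_{ab}L=G_{ab'}+G_{b'a}\,.
\end{equation}
For $\eta\ge\eta_0$, the quantities $G,L,S$ are $n^C$-Lipschitz in $(z,\eta)$. By a net argument, our very high probability bounds therefore hold simultaneously in $(z,\eta)$. We use this without further comment.

\paragraph{Cumulant expansion.}
A \emph{trace form} $\theta(x_1,\dots,x_k)$ is a product of normalized traces of words in $x_1,\dots,x_k\in M_n$, in which every letter occurs exactly once. An example is $\tr(x_1x_3)\tr(x_2x_5x_4)$. For $\ba\in\{1,\dots,N\}^k$ we write $e_\ba=(e_{a_1},\dots,e_{a_k})$.

\begin{lemma}\label{cumulant}
Fix $\ell\ge3$. There are multilinear forms $C_k(x_1,\dots,x_k;y_1,\dots,y_k)$ on $M_n$ such that for all smooth $F$,
\begin{equation}\label{expansion}
\E\big[X_{a_1b_1}F(X)\big]=\sum_{k=2}^{\ell}q^{2-k}\sum_{a_2,b_2,\dots,a_k,b_k}\E\big[C_k(e_\ba;e_\bb)\,\partial_{a_2b_2}\cdots\partial_{a_kb_k}F(X)\big]\,.
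\end{equation}
For $k<\ell$, the form $C_k$ is a linear combination of products $\theta(x)\theta'(y)$ of two trace forms, with deterministic coefficients of size $O(1)$. Moreover $C_2(e_\ba;e_\bb)=N^{-1}\delta_{a_1a_2}\delta_{b_1b_2}$. The form $C_\ell$ is random, and for every realization $|C_\ell(x;y)|\le C\prod_i\|x_i\|\|y_i\|$ for all $x,y$.
\end{lemma}

\begin{proof}
Consider first model (I), with any $d\ge1$. Represent the letters $x_i$ and $y_i$ on $\C^n\otimes\C^d$ by $x_i\otimes I$ and $Vy_iV^*$. A \emph{cycle} is a cyclic word in distinct letters. Its value is the trace of the corresponding product, divided by $n$ if the word contains a $y$-letter, and by $nd$ otherwise. Since $V$ has rank $n$, this value is bounded by the product of the norms of the letters.

A \emph{monomial} is a product of cycles that uses each of the $2k$ letters once. Let $\mathcal V_k$ be the space of formal linear combinations of monomials; its dimension depends only on $k$. A \emph{junction} is a place in a cycle where an $x$-letter meets a $y$-letter. A monomial without junctions has a deterministic value $\theta(x)\theta'(y)$.

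Let $T$ run over an orthonormal basis of the Hermitian $nd\times nd$ matrices. Let $\mathcal D_T$ be the derivative along $V\mapsto\e^{\ii sT}V$, and let $\Delta=\sum_T\mathcal D_T^2$. The flow inserts $\e^{\pm\ii sT}$ at every junction. We have
\[
\sum_TTBT=(\Tr B)I\,,\qquad\sum_T\Tr(TB)\Tr(TB')=\Tr(BB')\,.
\]
So the two factors $T$ produced by $\Delta$ act in one of three ways. At the same junction, they multiply the monomial by $-nd$. At two junctions of one cycle, they split that cycle, with coefficient $\pm n$ or $\pm nd$. At junctions of two different cycles, they merge these cycles, with coefficient $\pm1/n$. These rules define $\Delta$ on $\mathcal V_k$, compatibly with values, and
\[
-(nd)^{-1}\Delta=\mathcal J+\mathcal N+O(n^{-2})\,.
\]
Here $\mathcal J$ multiplies a monomial by its number of junctions, while $\mathcal N$ has bounded entries and increases the number of cycles. All these operators annihilate the monomials without junctions. On the quotient by those monomials, $\mathcal J+\mathcal N$ is triangular with diagonal entries at least $2$. Hence $(nd)^{-1}\Delta$ has a bounded inverse on the quotient. It follows that any $Q_k\in\mathcal V_k$ with bounded coefficients can be written as
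\[
Q_k=C_k-(nd)^{-1}\Delta\widetilde Q_k\,,
\]
where $C_k$ and $\widetilde Q_k$ have bounded coefficients and $C_k$ has no junctions.

Let $Q_1$ be $(\tilde d/d)^{1/2}$ times the cycle $x_1y_1$, so that $X_{ab}=q\,Q_1(e_a;e_b)$. Define recursively
\[
Q_{k+1}=n\sum_T\mathcal D_T\widetilde Q_k\cdot\mathcal D_TQ_1(x_{k+1};y_{k+1})\,.
\]
By the merging rule, this is an element of $\mathcal V_{k+1}$ with bounded coefficients. We integrate by parts with respect to the Haar measure and use $q^2=n^2d$. This gives
\[
\E[Q_kF]=C_k\,\E F+\frac1{nd}\sum_T\E\big[\mathcal D_T\widetilde Q_k\,\mathcal D_TF\big]=C_k\,\E F+\frac1q\sum_{a,b}\E\big[Q_{k+1}(\cdot,e_a;\cdot,e_b)\,\partial_{ab}F\big]\,.
\]
The form $C_1$ vanishes on traceless matrices. Iterating, and taking $C_\ell=Q_\ell$ in the last step, we get \eqref{expansion}. The choice $F=X_{a_2b_2}$ shows that $C_2$ is the covariance. By Schur orthogonality for the adjoint representation of $U(nd)$, the covariance equals $\tilde d\,d\,(n^2d^2-1)^{-1}\delta_{a_1a_2}\delta_{b_1b_2}=N^{-1}\delta_{a_1a_2}\delta_{b_1b_2}$.

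In model (II) we have $X=d^{-1/2}\sum_sX^{(s)}$, where the $X^{(s)}$ are independent copies of model (I) with $d=1$. We expand each of them. The $k$-th term acquires the factor $d\cdot d^{-k/2}n^{2-k}=q^{2-k}$, and $C_\ell$ is the average of the $d$ remainders.
\end{proof}

Together with Gaussian integration by parts, this shows that \eqref{expansion} also holds for $X^t$, with the same $C_2$ and with $C_k$ replaced by $t^{k/2}C_k$ for $k\ge3$. In the same way,
\begin{equation}\label{flow}
\frac{\dd}{\dd t}\E f(X^t)=\frac12\sum_{k=3}^{\ell}t^{k/2-1}q^{2-k}\sum_{\ba,\bb}\E\big[C_k(e_\ba;e_\bb)\,\partial_{a_1b_1}\cdots\partial_{a_kb_k}f(X^t)\big]
\end{equation}
for smooth $f$ whose derivatives grow at most polynomially.

\paragraph{Matrices of a given scale.}
For $x\in\C^N$ let $[x]=\sum_ax_ae_a\in M_n$ and $\|x\|_\op=\|[x]\|$. The Hilbert--Schmidt norm of $[x]$ is $|x|$. We regard trace forms as forms on $\C^N$ through $x\mapsto[x]$. For $i\ne j$, H\"older's inequality gives
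\begin{equation}\label{holder}
|\theta(x_1,\dots,x_k)|\le\frac{|x_i||x_j|}{n}\prod_{l\ne i,j}\|x_l\|_\op\le\frac{|x_i|}{\sqrt n}\prod_{l\ne i}\|x_l\|_\op\le\prod_l\|x_l\|_\op\,.
\end{equation}
For $T\in\C^{N\times N}$ define
\[
\Pi(T)=\sum_{a,b}T_{ab}(e_ae_b+e_be_a)\in M_n\,,\qquad\|T\|_\wedge=\inf\Big\{\sum_j\|x_j\|_\op\|y_j\|_\op:\ T=\sum_jx_jy_j^\top\Big\}\,.
\]
The map $\Pi$ plays the role of the two partial traces. It is positive, because $\Pi(xx^*)=[x][x]^*+[x]^*[x]$. It also satisfies $\Pi(T^\top)=\Pi(T)$ and $\Pi(I)=(2N/n)I$. We say that $T$ has \emph{scale} $s\in(0,1]$ if
\[
\|T\|\le s^{-3}\,,\qquad\|\Pi(|T|)\|\le n^{1+8\delta}s\,,\qquad\|\Pi(|T^*|)\|\le n^{1+8\delta}s\,.
\]
In that case $T^*$ and $T^\top$ have scale $s$ too. Every matrix of norm at most one has scale $1$.

\begin{lemma}\label{scale}
Let $T,T'$ have scales $s,s'$, and let $\Lambda=Cn^{8\delta}\log n$. For all $x\in\C^N$ and $B\in\C^{N\times N}$,
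\[
\text{\rm(a)}\ \ \|T\|_\wedge\le\Lambda ns\,,\qquad\text{\rm(b)}\ \ \|Tx\|_\op\le\frac{\Lambda\sqrt n\,|x|}{s}\,,\qquad\text{\rm(c)}\ \ \|TBT'\|_\wedge\le\frac{\Lambda n\|B\|}{ss'}\,.
\]
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^N$. The noncommutative Khintchine inequality (see \cite[Chapter 4]{Tro}) states that $\E\|\sum_cg_cy_c\|^2\le C\log n\,\|\sum_c(y_cy_c^*+y_c^*y_c)\|$ for $y_c\in M_n$. Equivalently, $\E\|B_1g\|_\op^2\le C\log n\,\|\Pi(B_1B_1^*)\|$ for all $B_1\in\C^{N\times N}$. As $B_1B_2^\top=\E(B_1g)(B_2g)^\top$, we obtain
\begin{equation}\label{khin}
\|B_1B_2^\top\|_\wedge\le C\log n\,\|\Pi(B_1B_1^*)\|^{1/2}\|\Pi(B_2B_2^*)\|^{1/2}\,.
\end{equation}
By polar decomposition, $T=B_1B_2^\top$ with $B_1B_1^*=|T^*|$, $B_2B_2^*=|T|^\top$ and $\|B_j\|\le s^{-3/2}$. This gives (a). The Cauchy--Schwarz inequality gives $\|B_1y\|_\op\le\|\Pi(B_1B_1^*)\|^{1/2}|y|$, and the choice $y=B_2^\top x$ proves (b). For (c), write $TBT'=(B_1B_0)B_2'^{\top}$ with $B_0=B_2^\top BB_1'$. Then $B_1B_0B_0^*B_1^*\le\|B\|^2(ss')^{-3}|T^*|$, and we apply \eqref{khin}.
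\end{proof}

\section{Estimates for the real Ginibre ensemble}\label{sec3}

In this section $A=W-z$. Part (i) of the next lemma is a weak form of the known concentration of the log-determinant \cite{TV}. Bounds like (ii) were proved in \cite{CESsv} for $\kappa\le CN^{-1/2}$, and in \cite{CESX} for complex matrices further outside the disc. We need the real case outside the disc, and we prove both parts by one computation.

\begin{lemma}\label{gin}
\begin{enumerate}
\item[(i)] For $-1/2\le\kappa\le15$ and $N^{-1}\le\eta\le2$,
\[
L_z(\eta)-N\log|z|^2\prec1+N\kappa_-^2+N\eta^{4/3}\,.
\]
\item[(ii)] Fix $C_0>0$ and let $-C_0N^{-1/2}\le\kappa\le15$. Put $K=\sqrt N\kappa$, $h=N(\kappa-\log(1+\kappa))$ and $\beta=N(\im z)^2$. For $0<y\le1$,
\[
\PP\big(\sigma_z\le yN^{-3/4}\big)\le C\e^{2|K|y^2}\big(y^2\e^{-h}+y\,\e^{-h/4-\beta/8}\big)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use $K,h,\beta$ in both parts. Note that $h\ge cK^2$ and $\e^{-N\kappa}|z|^{2N}=\e^{-h}$.

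\emph{Step 1. Two Gaussian formulas.} Let $M$ be a deterministic square matrix. Let $\Xi$ have independent centered entries, with variance $v_j$ in column $j$. Distinct multilinear monomials in these entries are orthogonal. Together with the Cauchy--Binet formula, this gives
\begin{equation}\label{second}
\E|\det(M+\Xi)|^2=\sum_{|I|=|J|}|J|!\prod_{j\in J}v_j\;|\det M_{I^cJ^c}|^2=\E\det\big(M^*M+\xi\diag(v_j)\big)\,,
\end{equation}
where $\xi$ is a standard exponential variable.

Next let $v\in\C^N$. After multiplication by a phase, $v=x_1+\ii x_2$ with orthogonal real vectors satisfying $|x_1|\ge|x_2|$. Set $p_j=2|x_j|^2/N$, $s_j=(1+p_j)^{-1}$ and $t_j=\sqrt Ns_j$. By the eigenvalue density of a $2\times2$ real Wishart matrix, the image of $\pi^{-N}\dd v$ is
\[
\frac{N^N}{4(N-2)!}(p_1p_2)^{(N-3)/2}(p_1-p_2)\,\dd p_1\dd p_2\,.
\]
Write $z=a+\ii b$, $m_1=ax_1-bx_2$ and $m_2=bx_1+ax_2$. Then $|Av|^2=\sum_j|Wx_j-m_j|^2$, and $Wx_1,Wx_2$ are independent. Therefore
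\[
\E\e^{-|Av|^2}=\prod_js_j^{N/2}\e^{-s_j|m_j|^2}=(s_1s_2)^{N/2}\exp\Big(-\frac N2|z|^2(2-s_1-s_2)-\frac{\beta(s_2-s_1)^2}{2s_1s_2}\Big)\,.
\]
By Stirling's formula, the image of $\pi^{-N}\E\e^{-|Av|^2}\dd v$ on $\{0<s_1<s_2<1\}$ is at most
\begin{equation}\label{density}
CN^{3/2}\e^{-N\kappa}\,\frac{s_2-s_1}{(s_1s_2)^{3/2}}\,\psi_1\psi_2\,\exp\Big(-\frac{\beta(s_2-s_1)^2}{2s_1s_2}\Big)\dd s_1\dd s_2\,,
\end{equation}
where
\begin{equation}\label{psi}
\psi_j=(1-s_j)^{(N-3)/2}\e^{N(1+\kappa)s_j/2}\le C\min\big\{\e^{h/2},\,\e^{Kt_j/2-t_j^2/4}\big\}\,.
\end{equation}
The first bound in \eqref{psi} follows by maximizing $\log(1-s)+(1+\kappa)s$. The second follows from $\log(1-s)\le-s-s^2/2$.

\emph{Step 2. Proof of (i).} We have $|v|^2\ge Np_1/2$ and $(s_2-s_1)(s_1s_2)^{-3/2}\le s_1^{-2}$. So \eqref{density} and \eqref{psi} yield
\[
\E\e^{-L_z(\eta)}=\pi^{-N}\int\e^{-\eta^2|v|^2}\,\E\e^{-|Av|^2}\dd v\le CN^{1/2}\eta^{-2}|z|^{-2N}\,.
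\]
In the other direction, expand $\det(A^*A+\eta^2)=\sum_{|I|=|J|}\eta^{2(N-|J|)}|\det A_{IJ}|^2$ and apply \eqref{second} to each minor. We get
\[
\E\e^{L_z(\eta)}=\sum_{l,j}\binom Nl\binom{N-l}j^2|z|^{2l}\frac{j!}{N^j}\,\eta^{2(N-l-j)}=\E\big(|z|^2+|\eta+g|^2\big)^N\,,
\]
where $g$ is a complex Gaussian of variance $1/N$. The right side is at most $|z|^{2N}\int_0^\infty2Nx\,\e^{N\varphi(x)}\dd x$, with $\varphi(x)=\log(1+(\eta+x)^2/|z|^2)-x^2$. For $x\ge C$ we have $\varphi(x)\le-x^2/2$. For $x\le C$ and $u=\eta+x$ we have
\[
\varphi(x)\le2\eta u+2\kappa_-u^2-cu^4\le C(\eta^{4/3}+\kappa_-^2)\,.
\]
Markov's inequality, applied to $\e^{\pm L_z(\eta)}$, proves (i).

\emph{Step 3. Proof of (ii).} Let $v=A^{-1}g$, where now $g$ is an independent standard complex Gaussian vector. Given $W$ with $\sigma_z\le yN^{-3/4}$, we have $|v|^2\ge N^{3/2}/y^2$ with probability at least $1/\e$. This inequality forces $t_1\le y^2$, so it suffices to bound $\PP(t_1\le y^2)$.

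The density of $v$ is $\pi^{-N}\E\e^{-|Av|^2}\cdot\E_v|\det A|^2$, where $\E_v$ is the expectation tilted by $\e^{-|Av|^2}$. Choose a real orthonormal basis that starts with $x_1/|x_1|$ and $x_2/|x_2|$. Under $\E_v$, the entries of $A$ in this basis are independent. The variances in the successive columns are $s_1/N,s_2/N,1/N,\dots,1/N$. Since $\E_vWx_j=(1-s_j)m_j$, the mean of $A$ is $M_0\oplus(-zI_{N-2})$, with
\[
M_0=\begin{pmatrix}-s_1a-\ii b&(1-s_2)b\sqrt{p_1/p_2}\\-(1-s_1)b\sqrt{p_2/p_1}&-s_2a-\ii b\end{pmatrix},\qquad\det M_0=s_1s_2|z|^2+\ii bz(s_1+s_2)\,.
\]
The squared norms of the two columns are $O(s_1^2+b^2)$ and $O(s_2^2+b^2s_2/s_1)$. With $u=\xi/N$, formula \eqref{second} gives
\[
\E_v|\det A|^2\le C\,\E\Big[(|z|^2+u)^{N-2}\big(s_2^2(s_1^2+b^2)+us_2(s_1s_2+b^2)+u^2s_1s_2\big)\Big]\,.
\]
We have $(1+u/|z|^2)^N\e^{-\xi}\le\exp(C\xi/\sqrt N-c\min\{\xi,\xi^2/N\})$. Hence $\E(|z|^2+u)^{N-2}u^j\le C|z|^{2N}N^{(1-j)/2}$ for $j\le2$, and
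\[
\E_v|\det A|^2\le C|z|^{2N}N^{-3/2}(1+t_2)^2\,t_2\,(t_1+\beta)\,.
\]
Combining this with \eqref{density}, we arrive at
\[
\PP(t_1\le y^2)\le C\e^{-h}\int_0^{y^2}\!\!\dd t_1\int_{t_1}^{\sqrt N}\!\!\dd t_2\;\frac{(t_2-t_1)(1+t_2)^2(t_1+\beta)}{t_1^{3/2}t_2^{1/2}}\,\psi_1\psi_2\exp\Big(-\frac{\beta(t_2-t_1)^2}{2t_1t_2}\Big).
\]
In the region $t_2\le2t_1$ we substitute $t_2=(1+x)t_1$. This part of the integral is at most
\[
C\e^{2|K|y^2}y^2\int_0^1x(1+\beta)\e^{-\beta x^2/4}\dd x\le C\e^{2|K|y^2}y^2\,.
\]
In the region $t_2>2t_1$, the last exponential is at most $\e^{-\beta/8}\e^{-\beta t_2/(16t_1)}$, and $\beta\e^{-\beta t_2/(16t_1)}\le Ct_1/t_2$. So the integrand is at most $C\e^{-\beta/8}(t_1t_2)^{-1/2}(1+t_2)^3\psi_1\psi_2$. The integral over $t_1$ is at most $Cy\,\e^{|K|y^2}$. We split the integral over $t_2$ at $4|K|$ and use \eqref{psi}, which bounds it by $C(1+|K|)^4\e^{h/2}\le C\e^{3h/4}$. This proves (ii).
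\end{proof}

\begin{corollary}\label{corgin}
Fix $\varepsilon,C_0>0$, and let $z\in\bD$. For the matrix $W$ the following hold.
\begin{enumerate}
\item[(a)] $\|\Pi(P_j)\|\prec n^{1+4\delta}\eta^{1/3}$ for $j=1,2$ and $\eta\in[\eta_0,1]$.
\item[(b)] $S_z(\eta_0)\prec n^{-2\delta}$ if $|z|\ge1+n^{-1+\varepsilon}$.
\item[(c)] $S_z(\eta_0)\prec n^{-\delta}+\mathbf 1(\sigma_z\le n^{\delta/2}\eta_0)$ if $|z|\ge1-C_0/n$, simultaneously in $z$.
\item[(d)] $\E S_z(\eta_0)\le n^{-\delta/3}$ if $||z|-1|\le C_0/n$.
\end{enumerate}
\end{corollary}

\begin{proof}
With very high probability $\|W\|\le3$, and then $S_z(\eta)\le N\eta^2$ for $|z|\ge4$. Together with \eqref{SL} and Lemma \ref{gin}(i), this gives
\begin{equation}\label{Sgin}
S_z(\eta)\prec1+N\kappa_-^2+N\eta^{4/3}\le Cn^{2+4\delta}\eta^{4/3}\,.
\end{equation}
The law of $W$ is invariant under conjugation by a Haar orthogonal matrix $O$. For a fixed real unit vector $x$, the matrix $[Ox]$ is a traceless GUE matrix divided by its Hilbert--Schmidt norm, so $\|Ox\|_\op\prec n^{-1/2}$. Applying this to the real and imaginary parts of the eigenvectors of $P_j$, we get $\|\Pi(P_j)\|\prec n^{-1}\Tr P_j$. This proves (a).

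For (b) we may assume $|z|\le4$. Lemma \ref{gin}(ii) with $y=1$ shows that $\sigma_z\ge N^{-3/4}$ with very high probability, and we apply \eqref{Sgap} and \eqref{Sgin}. The same two inequalities give (c). Part (d) follows from (c) and Lemma \ref{gin}(ii) with $y\asymp n^{-\delta/2}$.
\end{proof}

\section{Local bounds and comparison for $X^t$}\label{sec4}

This section contains the main part of the proof. We state the comparison theorem and reduce it to a differential inequality, Proposition \ref{prop}. That inequality rests on two estimates: Lemma \ref{power} for the terms of order at least four, and Lemma \ref{third} for the terms of order three.

We use two types of nonnegative observables. Each comes with a parameter $\eta$, and we always write $\rho=\eta^{1/3}$.
\begin{enumerate}
\item[(A)] $f=\tr M^p$, where $M=(n\rho)^{-1}\Pi(P_j(z,\eta))$. Here $p$ is a fixed positive integer, $j\in\{1,2\}$, $z\in\bD$ and $\eta\in[\eta_0,1]$.
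\item[(B)] $f=\phi(Y_1,\dots,Y_m)$, where $Y_i=\int L_z(\eta')\,\mu_i(\dd z,\dd\eta')$ and $m$ may depend on $n$. The $\mu_i$ are deterministic real measures on $\bD\times\{\eta_0,2\eta_0\}$ of total variation at most $Cn^\delta$. The function $\phi$ is smooth, and for every $l\ge1$,
\[
0\le\phi(y)\le\big(n+\max_i|y_i|\big)^C\,,\qquad\sum_{i_1,\dots,i_l}|\partial_{i_1}\cdots\partial_{i_l}\phi|\le C_l(1+\phi)\,.
\]
For this type we set $\eta=\eta_0$.
\end{enumerate}

\begin{theorem}\label{comp}
\begin{enumerate}
\item[(i)] For each $t\in[0,1]$, with very high probability,
\begin{equation}\label{local}
\|\Pi(P_j(z,\eta))\|\le n^{1+5\delta}\eta^{1/3}\qquad\text{for all }j\in\{1,2\},\ z\in\bD,\ \eta\in[\eta_0,1]\,.
\end{equation}
\item[(ii)] For every $f$ of type (B), we have $|\E f(X)-\E f(W)|\le Cn^{-10\delta}(1+\E f(W))$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop}
Let $f$ be of type (A) or (B), with parameter $\eta$. Suppose that for each $t$, with very high probability,
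\begin{equation}\label{apriori}
\|\Pi(P_j(z,\eta'))\|\le n^{1+7\delta}(\eta')^{1/3}\qquad\text{for all }j\in\{1,2\},\ z\in\bD,\ \eta'\in[\eta,1]\,.
\end{equation}
Then $\mathcal E=1+\E f(X^t)$ satisfies $|\dd\mathcal E/\dd t|\le Cn^{-10\delta}\mathcal E$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{comp}]
The bound \eqref{local} is trivial at $\eta=1$. Suppose that it holds for $\eta\in[\eta_1,1]$, and let $\max(n^{-\delta}\eta_1,\eta_0)\le\eta\le\eta_1$. Since $P_j(\eta')\le(\eta_1/\eta')P_j(\eta_1)$ for $\eta'\le\eta_1$, and $\Pi$ is positive, \eqref{apriori} holds. Proposition \ref{prop}, Gr\"onwall's inequality and Corollary \ref{corgin}(a) give $\E\tr M^p\le n^{1+4\delta p}$ for all $t$. As $\|M\|^p\le n\tr M^p$ and $p$ is arbitrary, we get $\|M\|\prec n^{4\delta}$. Thus \eqref{local} extends to the larger range of $\eta$. A bounded number of such steps proves (i). Part (ii) then follows from Proposition \ref{prop} and Gr\"onwall's inequality.
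\end{proof}

In the rest of this section we prove Proposition \ref{prop}. All quantities below are bounded by a fixed power of $n+\|W\|$. So, when estimating expectations, we may assume \eqref{apriori} and $\|X^t\|\le n^C$. Lemma \ref{cumulant} also holds for $X^\top$, and replacing $(X^t,z)$ by $((X^t)^\top,\bar z)$ exchanges $P_1$ and $P_2$. For type (A) we may therefore assume $j=1$.

\subsection{Power counting}

Let $\eta'\in[\eta,2\eta]$ be a spectral parameter that occurs in $f$. By \eqref{apriori}, the matrices $P_1$ and $P_2$ have scale $\rho$. We claim that
\begin{equation}\label{dyadic}
R\text{ is a sum of }O(\log n)\text{ matrices with scales in }[\rho,1]\,,\qquad2\rho R\text{ has scale }\rho\,.
\end{equation}
Indeed, $R=\sum\sigma(\sigma^2+\eta'^2)^{-1}uv^*$ in terms of the singular values and vectors of $A$. For $y=2^i\eta'<1$ with $i\ge0$, let $T_y$ be the part of this sum with $y\le\max(\sigma,\eta')<2y$. Its coefficients are at most $1/y\le5y/(\sigma^2+y^2)$. Hence $\|T_y\|\le1/y$, $|T_y^*|\le5P_1(y)$ and $|T_y|\le5P_2(y)$, so $T_y$ has scale $y^{1/3}$. The rest of $R$ has norm at most one. Summing these bounds gives $\|\Pi(|R|)\|+\|\Pi(|R^*|)\|\le Cn^{1+7\delta}$. Together with $\|R\|\le1/(2\eta)$, this proves \eqref{dyadic}.

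A \emph{diagram} of order $k\ge3$ is a multigraph on three vertices $I,J,\Omega$ of degrees $k,k,2r$, where $0\le r\le k$, with no loops at $\Omega$. It has $k+r$ edges, and each edge carries an $N\times N$ matrix. The vertices $I$ and $J$ carry trace forms. The vertex $\Omega$ carries a multilinear form $\omega$ with $|\omega(x_1,\dots,x_{2r})|\le\prod_i\|x_i\|_\op$. To evaluate a diagram, we assign an index in $\{1,\dots,N\}$ to each half-edge, multiply the entries of all matrices and forms, and sum over the indices. The \emph{value} of the diagram is $n^{2-k}(n\rho)^{-r}$ times this sum.

\begin{lemma}\label{power}
Consider a diagram whose edges have scales $1\ge s_1\ge\dots\ge s_{k+r}\ge\rho$. Suppose that all loops have scale $\rho$, that at least $r$ edges have scale $\rho$, and that $r\ge1$ or $\rho\le n^{-1/2}$. Then the absolute value of the diagram is at most
\[
\Lambda^{2k}\,\frac{s_3\cdots s_k}{s_1s_2}\,.
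\]
If the two trace forms are replaced by any $2k$-linear form bounded by the product of the norms $\|\cdot\|_\op$ of its arguments, then the absolute value is at most $\Lambda^{2k}n^2$.
\end{lemma}

\begin{proof}
To \emph{cut} an edge, we write its matrix as $\sum_jx_jy_j^\top$ and insert $x_j,y_j$ into the forms at its two ends. By Lemma \ref{scale}(a), cutting an edge of scale $s$ costs a factor $\Lambda ns$. Cutting all edges, and using $s_{k+1}=\dots=s_{k+r}=\rho$, proves the second claim.

For the first claim, select two edges of scales $s_1,s_2$, preferring non-loops in case of a tie. Cut all the other edges. We show that the selected edges together cost at most $\Lambda^2/(s_1s_2)$.

\emph{Case 1. Neither is a loop, and both meet $I$ or both meet $J$.} The form at that vertex is now bilinear. By \eqref{holder}, its matrix $B$ has norm at most $1/n$, times the norms of the inserted vectors, which are already paid for. The two edges and the vertex combine into a single edge $TBT'$, where $T,T'$ have scales $s_1,s_2$. By Lemma \ref{scale}(c), cutting this edge costs $\Lambda/(s_1s_2)$.

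\emph{Case 2. Neither is a loop, and Case 1 fails.} Then one edge joins $\Omega$ to $I$, and the other joins $\Omega$ to $J$. The forms at $I$ and $J$ are now linear. By \eqref{holder} they are given by vectors of length at most $n^{-1/2}$, again up to norms already paid for. By Lemma \ref{scale}(b), the two vectors that arrive at $\Omega$ have $\|\cdot\|_\op$ at most $\Lambda/s_1$ and $\Lambda/s_2$.

\emph{Case 3. A loop is selected.} Then the diagram has at most one non-loop. Hence $r=0$ and $\rho\le n^{-1/2}$. We cut each selected loop, at the cost $\Lambda n\rho\le\Lambda/\rho$. If a non-loop of scale $s$ remains, it costs $\Lambda/s$, as in Case 2.

Altogether the absolute value is at most $\Lambda^{k+r}n^{2-k}(n\rho)^{-r}n^{k+r-2}s_3\cdots s_{k+r}/(s_1s_2)$, which implies the claim.
\end{proof}

We now describe the derivatives of $f$. By the chain rule and \eqref{diff}, the tensor $\partial_{a_1b_1}\cdots\partial_{a_kb_k}f$ is a sum of boundedly many tensors $F_{\ba\bb}$ of the following form. We call them \emph{terms of order $k$}.

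For type (A), some $r\in\{1,\dots,k\}$ of the $p$ factors $M$ are differentiated, and
\[
F_{\ba\bb}=\mathfrak w\,(n\rho)^{-r}\sum_{u_1,\dots,u_{2r}}\tr\Big(M^{p_0}\prod_{i=1}^r\big(e_{u_{2i-1}}e_{u_{2i}}+e_{u_{2i}}e_{u_{2i-1}}\big)M^{p_i}\Big)\,\Gamma\,.
\]
Here $\sum_ip_i=p-r$, and $\mathfrak w$ is a constant with $|\mathfrak w|\le1$. The factor $\Gamma$ is a product of $k+r$ entries of $G$, in which each of the indices $a_i,b_i',u_i$ occurs once, and no entry has two $u$-indices. By H\"older's inequality, the trace defines a $2r$-linear form bounded by $2^r\tr M^{p-r}\le2^r(1+f)$ times the product of the norms $\|\cdot\|_\op$.

For type (B), there is $l\le k$ such that
\[
F_{\ba\bb}=\sum_{i_1,\dots,i_l}\partial_{i_1}\cdots\partial_{i_l}\phi\int\mathfrak w\,\Gamma\,\dd\mu_{i_1}\cdots\dd\mu_{i_l}\,.
\]
Here $\Gamma$ is a product of $k$ entries of Green functions taken at the integration variables, in which each of $a_i,b_i'$ occurs once. We allow $\mathfrak w$ to be any deterministic function of the integration variables with $|\mathfrak w|\le1$, and we set $r=0$.

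In both cases, the derivative of a term of order $k$ is a sum of boundedly many terms of order $k+1$. For trace forms $\theta,\theta'$ put
\[
\langle\theta,\theta',F\rangle=n^{2-k}\sum_{\ba,\bb}\theta(e_\ba)\theta'(e_\bb)F_{\ba\bb}\,.
\]
This is a superposition of diagrams of total weight at most $Cn^{k\delta}(1+f)$, where $I,J,\Omega$ carry the indices $a_i,b_i,u_i$ respectively. Only the indices at $J$ lie in the second block of $G$. Hence the non-loops at $J$, of which there are at most $k$, carry $R$ or $R^*$. All other edges carry $\ii P_1$ or $\ii P_2$ and have scale $\rho$. After the decomposition \eqref{dyadic}, Lemma \ref{power} applies. Since $s_3s_4\le s_1s_2$, it gives
\begin{equation}\label{high}
\E|\langle\theta,\theta',F\rangle|\le Cn^{20k\delta}\mathcal E\qquad\text{for }k\ge4\,.
\end{equation}
Its second claim shows that, for any $k\ge3$ and any random form $\Theta$ bounded by the product of the operator norms of its arguments,
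\begin{equation}\label{crude}
\E\Big|n^{2-k}\sum_{\ba,\bb}\Theta(e_\ba;e_\bb)F_{\ba\bb}\Big|\le Cn^{2+20k\delta}\mathcal E\,.
\end{equation}

\subsection{The third order terms}

\begin{lemma}\label{third}
For every term $F$ of order three and all trace forms $\theta,\theta'$, we have $|\E\langle\theta,\theta',F\rangle|\le Cn^{120\delta}\mathcal E$.
\end{lemma}

\begin{proof}
Let $\mathfrak m<\infty$ be the supremum of the left side over all $\theta,\theta'$ and all terms of order three, including all weights $\mathfrak w$. Fix one such choice. Each index $b_i$ belongs to one Green function entry, with some shift $z$. Put $\zeta_i=z$ if $b_i$ is the left index of that entry, and $\zeta_i=\bar z$ otherwise. Since $|\zeta_i|\ge1/2$, replacing $\mathfrak w$ by $\mathfrak w/(8\zeta_1\zeta_2\zeta_3)$ produces another term $\widetilde F$. We evaluate
\[
\mathcal T=\frac8n\sum_{\ba,\bb,\bc}\theta(e_\ba)\theta'(e_\bc)\,\E\big[X^t_{c_1b_1}X^t_{c_2b_2}X^t_{c_3b_3}\widetilde F_{\ba\bb}\big]
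\]
in two ways.

\emph{Step 1. The resolvent identity.} The sum over $b_i$ replaces the matrix $T$ on the corresponding edge by
\[
z^{-1}X^tT=T+z^{-1}AT\qquad\text{or}\qquad\bar z^{-1}T(X^t)^\top=T+\bar z^{-1}TA^*\,.
\]
Choosing the first summand three times gives $\E\langle\theta,\theta',F\rangle$. In each of the other seven contributions, some edge at $J$ is modified.

A modified non-loop carries $AR^*$ or $RA^*$. These matrices have norm at most one, and hence scale $1$. A modified loop carries, up to a phase, $AP_2=\eta'R$, or $P_2A^*=\eta'R^*$, or $AP_2A^*$, which has norm at most $\eta'$. By \eqref{dyadic}, each of these is $O(\rho^2)$ times a matrix of scale $\rho$. So Lemma \ref{power} still applies, and either $s_1=1$ or there is an extra factor $\rho^2$. As $s_3/(s_1s_2)\le1/s_1\le1/\rho$, we conclude that
\begin{equation}\label{T1}
\mathcal T=\E\langle\theta,\theta',F\rangle+O(n^{60\delta}\mathcal E)\,.
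\end{equation}

\emph{Step 2. The cumulant expansion.} Apply \eqref{expansion} for $X^t$ to the first factor $X^t$. In every resulting summand that does not contain $C_\ell$, apply it to the next surviving factor, and continue. A derivative that hits another factor $X^t_{c_ib_i}$ removes it, and places $(c_i,b_i)$ among the arguments of the cumulant.

Consider a contribution without $C_\ell$. It is indexed by a partition of $\{1,2,3\}$. Each block $B$ carries a factor $q^{2-k_B}C_{k_B}$ with $k_B\ge2$, times a power of $t$. The arguments of this factor are the pairs $(c_i,b_i)$ with $i\in B$, and $k_B-|B|$ new pairs, which differentiate $\widetilde F$. This produces terms of order $k=\sum_Bk_B$.

We sum over $\bc$, one block after another, with the identities
\[
\sum_c\tr(e_cx)\tr(e_cy)=\frac{\tr xy-\tr x\tr y}{n}\,,\qquad\sum_c\tr(e_cxe_cy)=n\tr x\tr y-\frac{\tr xy}{n}\,.
\]
The first index summed in each block occurs in two different traces, so it gives a factor $1/n$. Each other index gives at most a factor $n$. What remains is a bounded combination of trace forms. The total coefficient is
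\[
\frac1n\prod_Bq^{2-k_B}n^{|B|-2}=n^{2-k}\prod_Bd^{1-k_B/2}\,.
\]
Thus the contribution is $\prod_Bd^{1-k_B/2}$ times a bounded combination of quantities $\E\langle\theta_1,\theta_2,F'\rangle$, with $F'$ of order $k$.

If $k=3$, there is only one block, because $k_B\ge2$. The contribution is then $O(d^{-1/2}\mathfrak m)$. If $k\ge4$, we use \eqref{high}. There are at most three blocks, so the contribution is at most
\[
C\min\{1,d^{3-k/2}\}\,n^{20k\delta}\mathcal E\le Cn^{120\delta}\mathcal E\,.
\]

Finally, consider a contribution that contains $C_\ell$. It involves terms of order $k\ge\ell$, and its powers of $q$ multiply to at most $q^{9-k}$. Fix $\bc$, for which there are $N^3$ choices. The trace forms, the cumulants and the surviving factors $X^t$ then combine into one form in $(e_\ba;e_\bb)$ of norm $O(n^{C})$, where the exponent does not depend on $\ell$. By \eqref{crude}, the contribution is $O(n^{C}(n^{20\delta}d^{-1/2})^k\mathcal E)$, again with $C$ independent of $\ell$. This is $O(\mathcal E)$ if $\ell$ is large enough.

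We have shown that $|\mathcal T|\le Cd^{-1/2}\mathfrak m+Cn^{120\delta}\mathcal E$. Together with \eqref{T1}, this gives $\mathfrak m\le Cd^{-1/2}\mathfrak m+Cn^{120\delta}\mathcal E$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Insert Lemma \ref{third}, \eqref{high} and \eqref{crude} into \eqref{flow}. Since $q^{2-k}=d^{1-k/2}n^{2-k}$, we get
\[
\Big|\frac{\dd\mathcal E}{\dd t}\Big|\le C\Big(d^{-1/2}n^{120\delta}+\sum_{k=4}^{\ell-1}d^{1-k/2}n^{20k\delta}+d^{1-\ell/2}n^{2+20\ell\delta}\Big)\mathcal E\,.
\]
As $d\ge n^{1000\delta}$, the bracket is $O(n^{-10\delta})$ for a large fixed $\ell$.
\end{proof}

\section{Edge universality and the spectral gap}\label{sec5}

We first transfer the estimates of Section \ref{sec3} to $X$, which proves parts (ii) and (iii) of Theorem \ref{thm2}. We then show that Girko's formula may be regularized at $\eta_0$. Theorem \ref{thm1} follows by comparing moments of the regularized statistics, and the Gumbel law by comparing their maxima.

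\subsection{Proof of Theorem \ref{thm2} (ii) and (iii)}

\begin{lemma}\label{transfer}
\begin{enumerate}
\item[(i)] Let $Y=\int L\,\dd\mu-y_0$, with $\mu$ as in (B) and $|y_0|\le n^C$ deterministic. If $Y(W)\prec1$, then $Y(X)\prec1$, and $\E Y(X)^k=\E Y(W)^k+O(n^{-9\delta})$ for every fixed $k$.
\item[(ii)] Let $Y_1,\dots,Y_m$ be as in (B), with $m\le n^2$ and total variations at most $Cn^{\delta/2}$. Then
\[
\PP\big(\max_iY_i(X)\le1/3\big)\le\PP\big(\max_iY_i(W)\le2/3\big)+o(1)\,,
\]
and the same holds with $X$ and $W$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Theorem \ref{comp}(ii) to $Y^{2k}$ and $(1+Y^k)^2$. For (ii), let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[2/3,\infty)$. Let $\nu=(\log n)^2$ and $\phi(y)=\chi(\nu^{-1}\log\sum_i\e^{y_i})$. The derivatives of $\log\sum_i\e^{y_i}$ are the cumulant tensors of a random coordinate vector, so their $\ell^1$ norms are bounded independently of $m$. Thus $\phi(\nu Y_1,\dots,\nu Y_m)$ is of type (B). It remains to note that $0\le\nu^{-1}\log\sum_i\e^{\nu Y_i}-\max_iY_i\le2/\log n$.
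\end{proof}

Fix $C_0>0$ and an arbitrary $\varepsilon\in(0,\delta/100)$. For both $X$ and $W$, and for $z\in\bD$, we have
\begin{align}
L_z(\eta_0)-N\log|z|^2&\prec1+N\kappa_-^2&&\text{if }|z|\le4\,,\label{e1}\\
S_z(\eta_0)&\prec n^{-\delta}&&\text{if }|z|\ge1+n^{-1+\varepsilon}\,,\label{e2}\\
\E S_z(\eta_0)&\le4n^{-\delta/3}&&\text{if }||z|-1|\le C_0/n\,.\label{e3}
\end{align}
For $W$ these bounds were proved in Section \ref{sec3}. For $X$ we use Lemma \ref{transfer}(i). To get \eqref{e1}, apply it to the ratio of the two sides. To get \eqref{e2} and \eqref{e3}, apply it to $n^\delta(L_z(2\eta_0)-L_z(\eta_0))$ and to $L_z(2\eta_0)-L_z(\eta_0)$ respectively, and use \eqref{SL}.

If $z$ is an eigenvalue, then $S_z(\eta_0)\ge1$. Hence \eqref{e2} shows that, with very high probability,
\begin{equation}\label{radius}
\rad(X)\le1+n^{-1+\varepsilon}\,,\qquad\rad(W)\le1+n^{-1+\varepsilon}\,.
\end{equation}
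This proves Theorem \ref{thm2}(ii).

An eigenmatrix of $\Phi$ with eigenvalue $\lambda\ne1$ is traceless. So, in the setting of (iii), it is a multiple of $[x]$, where $|x|=1$ and $Xx=zx$ with $z\in\bD$. Then $xx^*\le\eta_0P_2(z,\eta_0)$, and \eqref{local} gives
\[
\|x\|_\op^2\le\|\Pi(xx^*)\|\le n^{1+5\delta}\eta_0^{4/3}\le n^{-1+5\delta}\,.
\]
Since $\delta$ is arbitrarily small, Theorem \ref{thm2}(iii) follows.

\subsection{Regularization of Girko's formula}

Everything in this subsection applies to both $X$ and $W$.

\begin{lemma}\label{subharmonic}
With very high probability the following holds for all $|w|=1$. The disc $\mathcal B_w=\{z:|z-w|\le2n^{-1+\varepsilon}\}$ contains at most $Cn^{3\varepsilon}$ eigenvalues, and
\[
N\int_{\mathcal B_w}\big(L_z(\eta_0)-L_z(0)\big)^2\,\dd^2z\le Cn^{8\varepsilon}\,.
\]
\end{lemma}

\begin{proof}
We use a classical fact. Let $u$ be subharmonic near the closed unit disc, with $u\le B$ and $u(0)\ge-B$. Then the Riesz mass and the $L^2$ norm of $u$ on $\{|z|\le1/2\}$ are $O(B)$. Indeed, $B-u$ is the sum of a nonnegative harmonic function and a Green potential, and each is at most $2B$ at the origin. Harnack's inequality controls the first. For the second, the Green function $\mathsf g$ of the disc satisfies $\|\mathsf g(\cdot,\lambda)\|_{L^2(|z|\le1/2)}\le C\mathsf g(0,\lambda)$ for all $\lambda$, and $\mathsf g(0,\lambda)\ge\log2$ for $|\lambda|\le1/2$.

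We apply this, after rescaling, to $u(z)=L_z(0)-N\log|z|^2$ on the disc of radius $6n^{-1+\varepsilon}$ around $z_*=(1+n^{-1+\varepsilon})w$. The concentric disc of half the radius contains $\mathcal B_w$. By \eqref{e1}, we have $|L_z(\eta_0)-N\log|z|^2|\le n^{3\varepsilon}$ on the whole disc, so $u\le n^{3\varepsilon}$. By \eqref{e2} and \eqref{L0}, we have $u(z_*)\ge-n^{3\varepsilon}-1$. The Riesz measure of $u$ is twice the eigenvalue counting measure, and both claims follow.
\end{proof}

Let $\mathcal B$ be a disc contained in some $\mathcal B_w$, with radius between $1/(n\log n)$ and $C/n$. Let $g$ be a real smooth function supported in $\mathcal B$, with $\|\nabla^2g\|_\infty\le C/\mathrm{area}(\mathcal B)$. Define
\[
Z(g)=\sum_{\lambda}g(\lambda)=\frac1{4\pi}\int\nabla^2g(z)\,L_z(0)\,\dd^2z\,,\qquad Y(g)=\frac1{4\pi}\int\nabla^2g(z)\,L_z(\eta_0)\,\dd^2z\,,
\]
where the sum runs over the eigenvalues and $\nabla^2$ is the Laplacian. Let $\overline S_{\mathcal B}$ be the average of $S_z(\eta_0)$ over $\mathcal B$. Where $S_z(\eta_0)\le1/2$ we use \eqref{L0}. The rest of $\mathcal B$ has relative area at most $2\overline S_{\mathcal B}$, and there we use the Cauchy--Schwarz inequality and Lemma \ref{subharmonic}. Thus, with very high probability, for all such $\mathcal B$ and $g$,
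\begin{equation}\label{ZY}
|Z(g)-Y(g)|\le n^{5\varepsilon}\big(\overline S_{\mathcal B}+\overline S_{\mathcal B}^{\,1/2}\big)\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}

Let $g_j(z)=f_j(\sqrt N(z-w_j))$, where the $f_j$ are real smooth functions supported in a fixed disc, with $\|f_j\|_{C^2}\le1$. Since $\varepsilon$ is arbitrary, Lemma \ref{subharmonic} gives $Z(g_j)\prec1$. Since $\log|z|$ is harmonic on the support of $g_j$, \eqref{e1} gives $Y(g_j)\prec1$. By \eqref{ZY} and \eqref{e3},
\[
\E|Z(g_j)-Y(g_j)|\le Cn^{5\varepsilon-\delta/6}\le Cn^{-\delta/10}\,.
\]
Hence $\E\prod_jZ(g_j)=\E\prod_jY(g_j)+O(n^{-\delta/11})$ for both matrices. By Lemma \ref{transfer}(i) and polarization, the values of $\E\prod_jY(g_j)$ for $X$ and for $W$ differ by $O(n^{-9\delta})$. So the two values of $\E\prod_jZ(g_j)$ differ by $O(n^{-\delta/11})$, uniformly in the $f_j$.

By inclusion--exclusion, the same is true for sums over distinct indices. Finally, a Fourier expansion writes any $F\in C_c^\infty(\C^k)$ as a linear combination of such products $f_1\otimes\dots\otimes f_k$, with absolutely summable coefficients. This proves Theorem \ref{thm1} with $c=\delta/11$.\qed

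\subsection{Proof of Theorem \ref{thm2} (i)}

Let $r(x)=1+\sqrt{\gamma_N/(4N)}+x/\sqrt{4N\gamma_N}$. Rider and Sinclair \cite[Theorem 1.1]{RS} proved that
\begin{equation}\label{RS}
\PP\big(\rad(W)\le r(x)\big)\to\exp(-\e^{-x}/2)\qquad\text{for every }x\in\R\,.
\end{equation}
Fix $x$, and put $r=r(x)$ and $\varrho=1/(n\log n)$. Cover the annulus $\{r+2\varrho\le|z|\le1+n^{-1+\varepsilon}\}$ by at most $n^2$ discs of radius $\varrho$ with centers in it. Let $\mathcal B_i$ be the concentric open discs of radius $2\varrho$. They lie in $\mathcal A=\{r<|z|\le1+2n^{-1+\varepsilon}\}$. Let $g_i\ge0$ be smooth, supported in $\mathcal B_i$ and equal to $1$ on the smaller disc, with $\|\nabla^2g_i\|_\infty\le C\varrho^{-2}$.

\emph{Step 1. The regularization is accurate in all discs at once.} Consider $W$ first. We use Lemma \ref{gin}(ii) with $y=N^{3/4}n^{\delta/2}\eta_0\asymp n^{-\delta/2}$. On $\mathcal A$ we have $Ky^2\le1$, $h=K^2/2+O(1)$ and $K\ge\sqrt{\gamma_N}+x/\sqrt{\gamma_N}$. Moreover $N\dd^2z=\frac12\sqrt N\,\dd K\,\dd(\arg z)$, and the integral of $\e^{-\beta/8}$ over $\arg z$ is $O(N^{-1/2})$. Since $\sqrt N\e^{-\gamma_N/2}=O(\log N)$, we obtain
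\[
N\int_{\mathcal A}\PP\big(\sigma_z\le n^{\delta/2}\eta_0\big)\,\dd^2z\le Cy^2\sqrt N\e^{-\gamma_N/2}+Cy\le Cn^{-\delta/2}\,.
\]
By Corollary \ref{corgin}(c),
\[
\max_i\overline S_{\mathcal B_i}\prec n^{-\delta}+N\int_{\mathcal A}\mathbf 1\big(\sigma_z\le n^{\delta/2}\eta_0\big)\,\dd^2z\,.
\]
Markov's inequality now shows that $\max_i\overline S_{\mathcal B_i}\le n^{-\delta/3}$ for $W$, with probability $1-o(1)$.

Apply Lemma \ref{transfer}(ii) to the averages of $n^{\delta/4}(L_z(2\eta_0)-L_z(\eta_0))$ over the discs $\mathcal B_i$. Together with \eqref{SL}, it shows that $\max_i\overline S_{\mathcal B_i}\le n^{-\delta/4}$ for $X$, with probability $1-o(1)$. By \eqref{ZY}, for both matrices,
\begin{equation}\label{all}
\max_i|Z(g_i)-Y(g_i)|\to0\quad\text{in probability.}
\end{equation}

\emph{Step 2. Comparison of the maxima.} If the spectral radius is at most $r$, then all $Z(g_i)$ vanish. If it lies in $[r+2\varrho,1+n^{-1+\varepsilon}]$, then some $Z(g_i)$ is at least $1$. Using \eqref{all}, Lemma \ref{transfer}(ii) for the statistics $Y(g_i)$, and \eqref{radius}, we get
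\[
\PP\big(\rad(X)\le r\big)\le\PP\big(\rad(W)\le r+2\varrho\big)+o(1)\,.
\]
The same holds with $X$ and $W$ exchanged. Since $\varrho\sqrt{N\gamma_N}\to0$ and the limit in \eqref{RS} is continuous in $x$, \eqref{RS} also holds for $X$. Finally, $\rad(X)=\sqrt d\,|\lambda_2|\,(1+O(n^{-2}))$. This proves Theorem \ref{thm2}(i).\qed

{\small
\begin{thebibliography}{99}
\bibitem{AN} G.~Aubrun and I.~Nechita, \emph{Realigning random states}, J. Math. Phys. 53 (2012).
\bibitem{BS} A.~Borodin and C.~D.~Sinclair, \emph{The Ginibre ensemble of real random matrices and its scaling limits}, Comm. Math. Phys. 291 (2009).
\bibitem{BCSZ} W.~Bruzda, V.~Cappellini, H.-J.~Sommers and K.~\.Zyczkowski, \emph{Random quantum operations}, Phys. Lett. A 373 (2009).
\bibitem{CCK} V.~Chernozhukov, D.~Chetverikov and K.~Kato, \emph{Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors}, Ann. Statist. 41 (2013).
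\bibitem{CES} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder, \emph{Edge universality for non-Hermitian random matrices}, Probab. Theory Related Fields 179 (2021).
\bibitem{CESsv} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder, \emph{Optimal lower bound on the least singular value of the shifted Ginibre ensemble}, Probab. Math. Phys. 1 (2020).
\bibitem{CESX} G.~Cipolloni, L.~Erd\H os, D.~Schr\"oder and Y.~Xu, \emph{On the rightmost eigenvalue of non-Hermitian random matrices}, Ann. Probab. 51 (2023).
\bibitem{CEX} G.~Cipolloni, L.~Erd\H os and Y.~Xu, \emph{Universality of extremal eigenvalues of large random matrices}, arXiv:2312.08325.
\bibitem{GJN} C.~E.~Gonz\'alez-Guill\'en, M.~Junge and I.~Nechita, \emph{On the spectral gap of random quantum channels}, arXiv:1811.08847.
\bibitem{Has} M.~B.~Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A 76 (2007).
\bibitem{He} Y.~He, \emph{Edge universality of sparse Erd\H os--R\'enyi digraphs}, arXiv:2304.04723.
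\bibitem{KY} A.~Knowles and J.~Yin, \emph{Anisotropic local laws for random matrices}, Probab. Theory Related Fields 169 (2017).
\bibitem{KNPPZ} R.~Kukulski, I.~Nechita, \L.~Pawela, Z.~Pucha\l a and K.~\.Zyczkowski, \emph{Generating random quantum channels}, J. Math. Phys. 62 (2021).
\bibitem{LSY} C.~Lancien, P.~Oliveira Santos and P.~Youssef, \emph{Limiting spectral distribution of random self-adjoint quantum channels}, arXiv:2311.12368.
\bibitem{LY} C.~Lancien and P.~Youssef, \emph{A note on quantum expanders}, arXiv:2302.07772.
\bibitem{LS} J.~O.~Lee and K.~Schnelli, \emph{Local law and Tracy--Widom limit for sparse random matrices}, Probab. Theory Related Fields 171 (2018).
\bibitem{Lev} T.~L\'evy, \emph{Schur--Weyl duality and the heat kernel measure on the unitary group}, Adv. Math. 218 (2008).
\bibitem{NP} I.~Nourdin and G.~Peccati, \emph{Cumulants on the Wiener space}, J. Funct. Anal. 258 (2010).
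\bibitem{Pis} G.~Pisier, \emph{Quantum expanders and geometry of operator spaces}, J. Eur. Math. Soc. 16 (2014).
\bibitem{RS} B.~Rider and C.~D.~Sinclair, \emph{Extremal laws for the real Ginibre ensemble}, Ann. Appl. Probab. 24 (2014).
\bibitem{Sin} C.~D.~Sinclair, \emph{Correlation functions for $\beta=1$ ensembles of matrices of odd size}, J. Stat. Phys. 136 (2009).
\bibitem{TV} T.~Tao and V.~Vu, \emph{Random matrices: universality of local spectral statistics of non-Hermitian matrices}, Ann. Probab. 43 (2015).
\bibitem{Tim} S.~Timhadjelt, \emph{Non-Hermitian expander obtained with Haar distributed unitaries}, arXiv:2406.10029.
\bibitem{Tro} J.~A.~Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015).
\end{thebibliography}
}

\end{document}
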